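# Liouville and rigidity theorems for the fractional Lane–Emden equation on manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gidas–Spruck theorem for $(-\Delta)^s u=u^p$, $0<s\le2$, on complete manifolds with nonnegative Ricci curvature, in the whole subcritical range. At the critical exponent we show that a positive solution forces the manifold to be Euclidean and the solution to be a bubble. No energy, decay, boundedness or volume assumption is made.

## 1. Introduction

Throughout, $(M^n,g)$ is complete, connected and noncompact, with $n\ge2$ and $\mathrm{Ric}\ge0$. For $f\ge0$ put
$$I_sf=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{t\Delta}f\,dt .$$
We study $(-\Delta)^su=u^p$ in the integral form $u=I_s(u^p)$.

**Known results.** On $\mathbb R^n$ there is no positive solution for $1<p<\frac{n+2s}{n-2s}$, and the critical solutions are classified (Chen–Li–Ou [6], Y. Y. Li [12]). The proofs use moving planes or spheres, which are unavailable on $M$. On $M$ the best results are the following.

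* For $s=1$, subcritical nonexistence is due to Gidas and Spruck [9]. Critical rigidity was known for $n\le5$ (see [7]) and was recently proved in all dimensions by He, Sun and Wang [10].
* For $s=2$ and $n\ge5$, Ma, Wu and Wu [14] proved subcritical nonexistence of superharmonic solutions. Li, Wu and Zhou [11] proved critical rigidity if $n=5$ and $\limsup_{x\to\infty}\Delta u\le0$. For general $n\geq 5$ they require finite or slowly growing energy.
* For non-integer $s$, I know of no result on general $M$ beyond the range $p\le n/(n-2s)$, which is governed by volume growth alone.

**Theorem.** *Let $s\in(0,1)\cup(1,2]$, $p>1$ and $(n-2s)p\le n+2s$. Suppose that a continuous function $u:M\to(0,\infty)$ satisfies $u=I_s(u^p)$. Then $n>2s$, $p=\frac{n+2s}{n-2s}$, $M$ is isometric to $\mathbb R^n$, and*
$$u(x)=c_{n,s}\Big(\frac{\Lambda}{1+\Lambda^2|x-x_0|^2}\Big)^{\frac{n-2s}2}$$
*for some $\Lambda>0$ and $x_0\in\mathbb R^n$.*

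With [9, 10], this settles both questions for all $0<s\le2$. The case $s>2$ is not treated here.

**Corollary.** *For the same $p$, the conclusion of the Theorem holds in each of the following cases.*

1. *$0<s<1$, and $u$ is a positive continuous distributional solution of $(-\Delta)^su=u^p$.*
2. *$s=2$, and $u$ is a positive $C^4$ solution of $\Delta^2u=u^p$ with $\Delta u\le0$.*

The hypotheses in [11] imply $\Delta u\le0$, as shown there. So part 2 removes their restrictions on dimension and energy.

**Method.** We use the idea of Dou, Shi, Wu and Zhu [8]. They build an *invariant tensor* that vanishes on the model solutions, and a *pseudo-invariant function* whose gradient is a contraction of this tensor. They then integrate a divergence inequality.

We do this for the extension of $u$ to $M\times(0,\infty)$ [3, 16], viewed as a hyperbolic eigenfunction as in [4]. The usual power of $u$ is replaced by the inverse of a Gegenbauer function. This produces two pseudo-invariant functions $W$ and $P$. We prove that $W\ge0$, and this makes $P$ a subsolution.

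The inequality $W\ge0$ is a gradient comparison in the spirit of Bakry and Qian [2]. For $s=2$ and critical $p$, its boundary value is the pointwise estimate of [11], which is also proved there by a continuity argument. To avoid assumptions at infinity we prove an estimate of Schoen's sup–inf type. That strategy was used for the $p$-Laplacian in [18, 10], with different proofs.

**Standard facts.** Write $H_t$ for the heat kernel and $|B|$ for volume. We use Bishop–Gromov comparison, $e^{t\Delta}1=1$, and the following.

* Positive solutions of the heat equation on $M\times(0,\infty)$ satisfy the Li–Yau inequality $|\nabla F|^2/F\le F_t+\frac n{2t}F$ and the resulting Harnack inequality [13]. In particular $t^{n/2}F$ is nondecreasing in $t$.
* With $d=d(x,z)$, we have $C^{-1}e^{-d^2/3t}\le|B(x,\sqrt t)|\,H_t(x,z)\le Ce^{-d^2/5t}$. The upper bound also holds with $\sqrt t|\nabla H_t|$ or $t|\partial_tH_t|$ in place of $H_t$ [13, 15].
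* Each ball $B_R$ carries a smooth cutoff $0\le\zeta_R\le1$, equal to $1$ on $B_{R/2}$, with $R|\nabla\zeta_R|+R^2|\Delta\zeta_R|\le C(n)$ [5].

## 2. The profile and the extension

Set
$$\delta=\frac{2s}{p-1},\qquad m=2\delta+2s,\qquad\sigma=\min(s,1),\qquad k=\lceil s\rceil .$$
The assumption on $p$ says exactly that $m\ge n$, with equality for the critical exponent. Note that $\delta p=\delta+2s$.

On $M\times(0,\infty)\ni(x,y)$ we use the product metric $\bar g$, with $D=(\nabla,\partial_y)$ and $\bar\Delta=\Delta+\partial_y^2$. Put $\tau=y^2/2$, so that $\partial_\tau=y^{-1}\partial_y$. Let $\ell(\tau)=\tau^{s-k}$ if $s<2$, and $\ell(\tau)=\log(1/\tau)$ if $s=2$.

The operator $\Box=y^2\bar\Delta-(m-1)y\partial_y$ satisfies, for every real $\alpha$,
$$y^{-\alpha}\big(\Box+\alpha(m-\alpha)\big)y^\alpha=y^2\Big(\bar\Delta+\frac{2\alpha+1-m}y\partial_y\Big).\tag{1}$$

For $V>-1$ define
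$$\Phi(V)=\int_0^\infty\frac{\xi^{\delta-1}\,d\xi}{(1+2V\xi+\xi^2)^{m/2}},\qquad a=-\frac{\Phi''}{\Phi'},\qquad b=Va,\qquad\chi=-\frac{V\Phi'}\Phi .$$
For $v>0$ define $\Psi$ and $\psi$ by
$$\Psi(v,\tau)=y^{-\delta}\Phi(v/y)=\int_0^\infty\frac{\xi^{\delta-1}\,d\xi}{(1+2v\xi+2\tau\xi^2)^{m/2}}=v^{-\delta}\psi(\tau/v^2).$$

**Lemma 1.**

(a) *$\Phi$ is a decreasing diffeomorphism of $(-1,\infty)$ onto $(0,\infty)$. Moreover $a>0>a'$, and*
$$(V^2-1)\Phi''+(m+1)V\Phi'+\delta(m-\delta)\Phi=0.\tag{2}$$

(b) *For some $c_*>0$, locally uniformly in $v>0$ as $\tau\to0$,*
$$(-1)^k\partial_\tau^k\Psi=c_*v^{-\delta p}\ell(\tau)+O(1).$$

(c) *For some $\beta>0$, as $V\to\infty$,*
$$\chi=\delta-(2\sigma\beta+o(1))V^{-2\sigma},\qquad V\chi'=O(V^{-2\sigma}),$$
$$b=\delta+1+O(V^{-2\sigma}),\qquad Vb'=\Big(\frac{4\sigma^2(\delta+2\sigma)\beta}\delta+o(1)\Big)V^{-2\sigma}.$$
*In particular $-V^2a'=b-Vb'\to\delta+1$.*

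(d) *On $[1,\infty)$ we have $b'>0$ and $b<\delta+1$.*

*Proof.* (a) The function $T=(1+2V\xi+\xi^2)^{-m/2}$ satisfies Gegenbauer's identity
$$(V^2-1)T_{VV}+(m+1)VT_V=\xi\partial_\xi(\xi\partial_\xi+m)T .$$
Integration by parts gives (2). The integral defining $\Phi$ diverges at $V=-1$ and tends to $0$ at infinity. The function $-\Phi'$ is an integral of positive, decreasing, strictly log-convex functions of $V$. Hence $a>0>a'$.

(b), (c) In the variable $z=1/(2V^2)$, equation (2) becomes an equation for $\psi$ with a regular singular point at $0$ and exponents $0$ and $s$. So $\psi=\psi_0+z^s\psi_1$ with $\psi_0,\psi_1$ analytic at $0$. If $s=2$, the factor $z^s$ is replaced by $z^2\log z$.

By the integral formula, $(-1)^j\psi^{(j)}(z)$ is positive, and its limit as $z\downarrow0$ is finite and positive if $j<s$ and infinite otherwise. This gives (b). It also gives
$$\Phi=\psi(0)V^{-\delta}\big(1-\beta V^{-2\sigma}+o(V^{-2\sigma})\big),\qquad\beta>0 .$$
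This expansion may be differentiated termwise, and (c) follows.

(d) Differentiating (2) gives
$$(1-V^{-2})(b^2+b-Vb')=(m+3)b-(\delta+1)(m-\delta+1).$$
Differentiate again. At $V=1$ we get $(m+5)b'=2(b^2+b)>0$. At a first zero $V>1$ of $b'$ we would get $(1-V^{-2})Vb''=2V^{-3}(b^2+b)>0$, which is impossible. So $b$ increases to $\delta+1$. ∎

Multiplying $u$ by a constant, we may assume that $u=I_sf$ with $f=\kappa u^p$, where $\kappa>0$ is chosen below. Set
$$F=e^{t\Delta}f,\qquad w(x,y)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-y^2/4t}F(x,t)\,dt,\qquad U=y^\delta w .$$

**Lemma 2.**

(a) *$U$ is bounded, and $\Box U+\delta(m-\delta)U=0$.*

(b) *$y|D\log U|\le\delta$.*

(c) *All $x$-derivatives of $w$, and also of $w_\tau$ if $s>1$, are continuous up to $y=0$. We have $w(\cdot,0)=u$. For a constant $c_s>0$, locally uniformly in $x$,*
$$(-1)^k\partial_\tau^kw=c_sf\,\ell(\tau)+O(1).$$

*Proof.* (a) Since $u$ is finite, the Harnack inequality shows that $F$ is finite everywhere. By Tonelli's theorem and the monotonicity of $t^{n/2}F$,
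$$e^{t\Delta}u=\frac1{\Gamma(s)}\int_0^\infty r^{s-1}F(\cdot,t+r)\,dr\ge ct^sF .$$
Jensen's inequality gives $F\ge\kappa(e^{t\Delta}u)^p$. Hence
$$F\le Ct^{-s-\delta/2},\tag{3}$$
and $U$ is bounded. Integration by parts in $t$ gives $\bar\Delta w+\frac{1-2s}yw_y=0$. Now apply (1) with $\alpha=\delta$.

(b) Let $\mathbb E$ denote the mean with respect to $t^{s-1}e^{-y^2/4t}F\,dt$, and put $X=-yw_y/w=\mathbb E[y^2/2t]$. The Li–Yau inequality, $n\le m$ and integration by parts give
$$\mathbb E\big[t|\nabla\log F|^2\big]\le\mathbb E\big[tF_t/F+m/2\big]=\delta-X/2 .$$
By Cauchy–Schwarz, $y^2|\nabla\log w|^2\le2X(\delta-X/2)$. Adding $(y\partial_y\log U)^2=(\delta-X)^2$ proves (b).

(c) First we show that $u$ is smooth. Let $\zeta\in C_c^\infty(M)$ equal $1$ near a compact set $E$. Near $E$, the function $e^{t\Delta}((1-\zeta)f)$ is smooth up to $t=0$. For $t\le1$ and $\alpha'>\alpha\geq 0$ we have the usual smoothing estimate
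$$\|e^{t\Delta}(\zeta f)\|_{C^{\alpha'}(E)}\le Ct^{-(\alpha'-\alpha)/2}\|\zeta f\|_{C^\alpha}.$$
For $t\ge1$, interior estimates show that all derivatives of $F$ obey (3) on $E$. Thus $f\in C^\alpha_{\rm loc}$ implies $u\in C_{\rm loc}^{\alpha'}$ for $\alpha'<\alpha+2s$.

By iteration $u$ is smooth, so $F$ is smooth on $M\times[0,\infty)$. Now differentiate under the integral and use $F=f+O(t)$. ∎

We fix $\kappa$ by the condition $c_s\kappa=c_*\psi(0)^{-p}$.

## 3. The invariant tensor

For a parameter $\lambda\in(0,1]$, define
$$V=\Phi^{-1}(\lambda U),\qquad v=yV,\qquad P=\frac{v_y}y,\qquad S=D^2v-P\bar g,$$
$$W=V^2-1-y^2|DV|^2=2vP-|Dv|^2-1 .$$
The model is $v=\frac12(1+|x|^2+y^2)$ on $\mathbb R^{n+1}_+$, where $S=0$, $W=0$ and $P=1$. In general,
$$DP=y^{-1}S(\partial_y),\qquad DW=2v\,DP-2S(Dv).$$
So $P$ and $W$ are pseudo-invariant in the sense of [8].

From now on $a,b,\chi$ and their derivatives are evaluated at $V$. Put
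$$L=\bar\Delta+\frac{2b-m+1}y\partial_y-\frac{2a}y\langle Dv,D\,\cdot\,\rangle,\qquad Z=Vb'-a'(1+W).$$

**Lemma 3.** *The following identities hold:*
$$\bar\Delta v=(m+1)P-\frac ayW,\tag{4}$$
$$LP=\frac W{y^2}\Big(-a'P+\frac{b'}y\Big),\tag{5}$$
$$\tfrac12LW=\frac Z{y^2}W-|S|^2-(m-n)P^2-\mathrm{Ric}(\nabla v,\nabla v).\tag{6}$$

*Proof.* Lemma 2(a) and (2) give $\Box V=(m+1)V-aW$. Substituting $V=v/y$ gives (4).

Write $\alpha=a/y$. We have $V_y=P-V/y$ and
$$W_y=2vP_y-2y\langle Dv,DP\rangle.\tag{7}$$
Differentiating (4) in $y$ gives
$$y\bar\Delta P=(m-1)P_y-\alpha W_y-\alpha_yW.\tag{8}$$
Since $-y\alpha_y=-a'P+b'/y$, equations (7) and (8) give (5).

Bochner's formula and (4) give
$$\tfrac12\bar\Delta W=v\bar\Delta P-(m-1)\langle Dv,DP\rangle+\langle Dv,D(\alpha W)\rangle+P\bar\Delta v-|D^2v|^2-\mathrm{Ric}(\nabla v,\nabla v).$$
Inserting (8) and (7), we obtain
$$\tfrac12LW=P\bar\Delta v-|D^2v|^2-\mathrm{Ric}(\nabla v,\nabla v)+W\langle yDV,D\alpha\rangle .$$
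By (4), $P\bar\Delta v-|D^2v|^2=-|S|^2-(m-n)P^2+\alpha PW$. Finally,
$$\alpha P+\langle yDV,D\alpha\rangle=y^{-2}\big(b+a'y^2|DV|^2\big)=y^{-2}Z .$$
This proves (6). ∎

The next lemma expresses the nonlinear equation as a boundary condition.

**Lemma 4.** *The function $v$ extends to $y=0$ with value $v_0=(\psi(0)/(\lambda u))^{1/\delta}$. All $x$-derivatives of $v$, and also of $P$ if $s>1$, are continuous up to $y=0$. Locally uniformly in $x$, as $y\to0$:*

(a) *If $\lambda<1$, then $W\to+\infty$ when $s<1$, and $W_\tau\to-\infty$ when $s>1$.*

(b) *If $\lambda=1$, then $P$ is bounded when $s<1$, and $P_\tau$ is bounded when $s>1$.*

*Proof.* As $y\to0$ we have $U\to0$, so $V\to\infty$ and $\lambda w=\Psi(v,\tau)$. The first assertions follow from Lemma 2(c) and implicit differentiation, since $\Psi_v<0$ up to $\tau=0$. Differentiating $k$ times in $\tau$ gives
$$(-1)^k\Psi_v\,\partial_\tau^kv=\big(\lambda c_sf-c_*v^{-\delta p}\big)\ell(\tau)+O(1).\tag{9}$$
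By the choice of $\kappa$, the bracket tends to $(\lambda-\lambda^p)c_sf$. Recall also that $P=v_\tau$ and $W=2P(v-\tau P)-|\nabla v|^2-1$.

Let $\lambda<1$. If $s<1$, then $P\asymp\tau^{s-1}$, so $W\to+\infty$. If $s>1$, then $P_\tau\to-\infty$, and
$$W_\tau=(2v-4\tau P)P_\tau-2\langle\nabla v,\nabla P\rangle\to-\infty .$$

Let $\lambda=1$. The bracket in (9) is then $O(|v-v_0|)$. If $s>1$, this is $O(\tau)$, so $P_\tau$ is bounded. If $s<1$, then $|v_\tau|\le C+C\tau^{s-1}|v-v_0|$. Gronwall's lemma gives $v-v_0=O(\tau)$, so $P$ is bounded. ∎

## 4. The sharp gradient estimate

**Proposition 5.** *For every $\lambda\in(0,1]$ we have $W\ge0$. Consequently $V\ge1$.*

*Proof.* It suffices to treat $\lambda<1$. Put $q=1+W$. By the definition of $V$,
$$W=\frac{V^2}{\chi^2}\Big(\mathcal K(V)-y^2|D\log U|^2\Big),\qquad\mathcal K(V)=(1-V^{-2})\chi^2.\tag{10}$$
So Lemmas 2(b) and 1(c) give
$$q\ge-\Big(\frac{4\sigma\beta}\delta+o(1)\Big)V^{2-2\sigma}\quad(V\to\infty),\qquad -W\le CV^{2-2\sigma}\quad(V\ge\tfrac12).\tag{11}$$

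Call $\lambda<1$ *admissible* if $V\ge\frac12$ everywhere and one of the following holds:

(i) $Z\ge c_0V^{-2\sigma}$ everywhere, for some $c_0>0$;

(ii) $s<1$ and $V\ge V_*$ everywhere, where $V_*$ is a large constant fixed in Step 1.

*Step 1: a barrier.* Let $\lambda$ be admissible. Put $\rho=v$ if $s>1$, and $\rho=y$ if $s<1$. We construct a function $\mathcal B>0$ and constants $\theta,c_1>0$ such that, on $\{W<0\}$,
$$\frac{2Z}{y^2}-\frac{L\mathcal B}{\mathcal B}\ge c_1\Big(\frac1{\rho^2}+\frac{|Dv|^2}{v^2}\Big),\qquad\frac{-W}{\mathcal B}\le C\rho^{-\theta},\qquad|\nabla\log\mathcal B|\le C\frac{|\nabla v|}v.\tag{12}$$
On $[\frac12,\infty)$ the function $b$ lies between two positive constants. From (4) and $2vP=q+|Dv|^2$,
$$\frac{Lv^\theta}{v^\theta}=\frac\theta{v^2}\big(q+b-(b-\theta)|Dv|^2\big).\tag{13}$$
If $s>1$, take $\mathcal B=v^\theta$ with $\theta$ small. Then (12) follows from (i), (11), (13) and $q<1$.

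If $s<1$, let $0<\theta\le1-s$ and $A\ge0$, and take
$$\gamma=2-2s-\theta,\qquad\mathcal B=(A+V^\gamma)v^\theta,\qquad\nu=\frac{\gamma V^\gamma}{A+V^\gamma}.$$
The last two bounds in (12) follow from (11) and the definition of $\mathcal B$. On $\{W<0\}$,
$$\frac{y^2LV^\gamma}{\gamma V^\gamma}=m+1-\frac{bW}{V^2}+(\gamma-1-2b)\Big(1-\frac q{V^2}\Big)=-\theta+O(V^{-2s}).$$
Also $2\langle D\log V,D\log v\rangle=(|Dv|^2-q)/v^2$. With (13), this gives
$$\frac{y^2L\mathcal B}{\mathcal B}\le\nu(-\theta+CV^{-2s})+C\theta V^{-2s}-\theta(b-\theta-\nu)\frac{|Dv|^2}{V^2},\tag{14}$$
where $C$ is independent of $\theta$, $A$ and $\lambda$. As $V\to\infty$,
$$b-\theta-\nu\ge b-2+2s\longrightarrow\frac m2+s-1>0 .$$

In case (ii), take $A=0$ and $\theta=1-s$. By (11), $Z\ge-CV^{-2s}$. So (14) gives (12) if $V_*$ is large enough.

In case (i), choose the constants in the following order.

* Take $\theta$ so small that $C\theta\le c_0$ and $4\theta\le\inf b$.
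* Take $V_1$ so large that, for $V\ge V_1$, we have $CV^{-2s}\le\theta/2$ and $b-2+2s$ is bounded below by a positive constant.
* Take $A$ so large that $C\nu\le c_0/2$ and $4\nu\le\inf b$ for $V\le V_1$.

Since $\nu\ge\nu(V_1)>0$ for $V\ge V_1$, (14) again gives (12).

*Step 2: if $\lambda$ is admissible, then $W\ge0$.* Suppose that $h=-W/\mathcal B$ is positive somewhere. Let $\zeta=\zeta_R(x)$, with a fixed centre and $R$ large.

By (12), $h\le Cy^{-\theta}$. By Lemma 4(a), for $x\in\operatorname{supp}\zeta$ and small $y$, the function $h$ is negative if $s<1$ and increasing in $y$ if $s>1$. So $\zeta^\theta h$ attains a positive maximum at a point with $y>0$. There,
$$h_y=0,\qquad|\nabla\log h|\le\frac C{R\zeta},\qquad\frac{\bar\Delta h}h\le\frac C{R^2\zeta^2}.$$
At this point (6) and (12) yield
$$c_1\Big(\frac1{\rho^2}+\frac{|Dv|^2}{v^2}\Big)\le\frac{Lh+2\langle D\log\mathcal B,Dh\rangle}h\le\frac C{R^2\zeta^2}+\frac C{R\zeta}\frac{|\nabla v|}v .$$
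Thus $\rho\ge cR\zeta$, and so $\max\zeta^\theta h\le CR^{-\theta}$. Letting $R\to\infty$ gives a contradiction.

*Step 3: continuation in $\lambda$.* Since $U$ is bounded, $\inf V\to\infty$ as $\lambda\to0$. If $s<1$, small $\lambda$ therefore satisfy (ii). If $s>1$, they satisfy (i), because (11) and Lemma 1(c) give
$$Z\ge\frac{4\beta}\delta\big((\delta+2)-(\delta+1)+o(1)\big)V^{-2}.$$

Suppose that $W\ge0$ for the parameter $\lambda_0$. Since $V>-1$, we have $V\ge1$ for this parameter. Let $\lambda=e^t\lambda_0<1$ with $t\ge0$ small.

We have $\partial\log V/\partial\log\lambda=-1/\chi$. On $[\frac12,\infty)$, the function $1/\chi$ is bounded and $|V\mathcal K'(V)|\le CV^{-2\sigma}$. The gradient term in (10) does not depend on $\lambda$. Hence, for the parameter $\lambda$,
$$V\ge e^{-Ct},\qquad W\ge-CtV^{2-2\sigma}.$$
By Lemma 1, $Vb'-a'\ge cV^{-2\sigma}$ and $|a'|\le CV^{-2}$ on a neighbourhood of $[1,\infty)$. So (i) holds for $t\le t_0$, where $t_0>0$ is independent of $\lambda_0$. Finitely many applications of Step 2 reach every $\lambda<1$. ∎

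## 5. Proof of the Theorem

From now on $\lambda=1$. Proposition 5 gives $2vP\ge1+|Dv|^2\ge1+y^2P^2$ and $y|DV|\le V$. Therefore
$$\frac1{2v}\le P\le\frac{2v}{y^2},\qquad|\nabla\log v|\le\frac1y.\tag{15}$$
In particular, $v$ is increasing in $y$ and $v/y^2$ is nonincreasing in $y$. Since $V\ge1$, we also have
$$w\asymp v^{-\delta},\qquad\varphi:=-\Psi_v(v,\tau)=-y^{-\delta-1}\Phi'(V)\asymp v^{-\delta-1}.\tag{16}$$

Multiplying all lengths by $\Lambda$ and $u$ by $\Lambda^{-\delta}$ preserves the equation. This rescaling replaces $v$ by $\Lambda v$ and $P$ by $P/\Lambda$.

### 5.1. The divergence inequality

Define a space $Y$ with a measure $\mathfrak m$ as follows.

* If $s<2$, let $Y=M\times[0,\infty)$ and $d\mathfrak m=y^{3-2s}dx\,dy$. Pointwise statements on $Y$ then refer to $y>0$.
* If $s=2$, let $Y=M\times\{0\}$ and $d\mathfrak m=dx$. On $Y$, read $\nabla$ for $D$.

Write $\operatorname{div}_{\mathfrak m}$ for the corresponding divergence.

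**Lemma 6.** *We have*
$$\operatorname{div}_{\mathfrak m}(\varphi^2DP)\ge0,\tag{17}$$
*with strict inequality where $W>0$. On any open set where $P\le1$, the function $\Theta=\varphi(1-P)$ satisfies $\operatorname{div}_{\mathfrak m}D\Theta\le0$. Both inequalities also hold weakly on $Y$, with test functions that need not vanish at $y=0$.*

*Proof.* We have
$$\operatorname{div}_{\mathfrak m}D\Theta=(1-P)\operatorname{div}_{\mathfrak m}D\varphi-\varphi^{-1}\operatorname{div}_{\mathfrak m}(\varphi^2DP).$$
So the inequality for $\Theta$ follows once we prove (17) and $\operatorname{div}_{\mathfrak m}D\varphi\le0$.

Let $s<2$. Then $L=\varphi^{-2}\operatorname{div}_{\mathfrak m}(\varphi^2D\,\cdot\,)$, so (17) follows from (5) and Lemma 1. For $G=-\Phi'(V)$, the derivative of (2) and the identity $\Box V=(m+1)V-aW$ give
$$\Box G+(\delta+1)(m-\delta-1)G=\big(2b-2(\delta+1)+a'W\big)G\le0 .$$
By (1) with $\alpha=\delta+1$, this says that $\operatorname{div}_{\mathfrak m}D\varphi\le0$.

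We now check the behaviour at $y=0$. If $1<s<2$, Lemma 4 shows that $P$ and $\Theta$ are locally Lipschitz in $(x,\tau)$. Their fluxes through $\{y=\varepsilon\}$ are therefore $O(\varepsilon^{4-2s})$.

If $s<1$, then $P$ and $\Theta$ are locally bounded. A cutoff that vanishes on $\{y<\varepsilon\}$ and equals $1$ on $\{y>2\varepsilon\}$ has local energy $O(\varepsilon^{2-2s})$. Caccioppoli's inequality with these cutoffs shows that $P$ and $\Theta$ have locally finite energy. Letting $\varepsilon\to0$ gives the weak inequalities.

Let $s=2$, so that $m=2\delta+4$. In the variable $\tau$,
$$LP=\Delta P+2\tau P_{\tau\tau}+(2b-m+2)P_\tau-\frac{2b}v\big(\langle\nabla v,\nabla P\rangle+2\tau PP_\tau\big).$$
Fix $x$. Since $P_\tau$ is bounded, $\tau P_{\tau\tau}\to0$ along some sequence $\tau\to0$. Also $2b-m+2\to0$. Thus (5) gives, at $y=0$,
$$\Delta P-2(\delta+1)\langle\nabla\log v,\nabla P\rangle\ge(\delta+1)WP/v^2 .$$
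This is (17), because $\varphi=\delta\psi(0)v^{-\delta-1}$ at $y=0$. There (4) reads
$$\Delta v=mP-(\delta+1)W/v.\tag{18}$$
Hence $v\Delta v\ge(\delta+2)|\nabla v|^2$, which means $\Delta\varphi\le0$. ∎

The space $(Y,\mathfrak m)$ is doubling and satisfies the scale-invariant $L^2$ Poincaré inequality. Indeed, both $M$ and the half-line with weight $y^\alpha$, $\alpha>-1$, have these properties, and they pass to products.

We therefore have Moser's weak Harnack inequality [1, Ch. 8], in the following form. Let $Q_r=Y\cap(B(x_0,r)\times[0,r))$. Every nonnegative weak supersolution $\Theta$ in $Q_{4r}$ satisfies
$$\Big(\frac1{\mathfrak m(Q_{2r})}\int_{Q_{2r}}\Theta^{\varepsilon_0}d\mathfrak m\Big)^{1/\varepsilon_0}\le C\inf_{Q_{2r}}\Theta,\tag{19}$$
where $\varepsilon_0,C>0$ depend only on $n$ and $s$.

### 5.2. A good annulus

In the next two lemmas $B_r=B(x_0,r)$. Constants depend only on $n,s,p$, and on $K$ where indicated.

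**Lemma 7.** *For each $K$ there are $\eta_K,C_K>0$ with the following property. Suppose that $v(\cdot,0)\ge\frac12$ on $B_{2r}$ and $v(x_0,r)\ge r^2/K$. Then there is an interval $[\rho,\rho+\eta_Kr]\subset(r,2r)$ such that $v(x,y)\ge r^2/C_K$ in each of the following cases:*

* *$d(x_0,x)$ lies in this interval and $y\ge0$;*
* *$x\in B_{2r}$ and $y\ge r$.*

*Proof.* The second case follows from (15). With (16) it gives $w(\cdot,r)\le C_Kr^{-2\delta}$ on $B_{2r}$. The lower heat kernel bound then yields
$$\int_{B_{3r}}f\le Cr^{-2s}|B_r|\,w(x_0,r)\le C_Kr^{-m}|B_r|.\tag{20}$$
For $x\in B_{2r}$ and $t\le r^2$, volume comparison and $m\ge n$ give
$$H_t(x,z)\le C\frac{r^m}{|B_r|}\,t^{-m/2}e^{-d(x,z)^2/5t}.\tag{21}$$

Divide $B_{2r}\setminus B_r$ into $J$ annuli of width $r/J$. One of them, $\mathcal A=\{\rho_1<d(x_0,\cdot)<\rho_2\}$, carries at most the fraction $1/J$ of the integral in (20). On $\mathcal A$ we have $u\le C$. For $x\in\mathcal A$, Jensen's inequality and (21) give
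$$\int_0^{r^2}t^{s-1}e^{t\Delta}(1_{\mathcal A}u^{p-1})(x)\,dt\le\int_0^\infty t^{s-1}\min\Big\{C,\Big(\frac{C_K}{Jt^{m/2}}\Big)^{\frac{p-1}p}\Big\}dt=:\omega_J .$$
Since $\frac m2\cdot\frac{p-1}p=\frac{2ms}{m+2s}>s$, we have $\omega_J\to0$ as $J\to\infty$.

For $x\in\mathcal A$ put $h(x)=\min\{d(x_0,x)-\rho_1,\ \rho_2-d(x_0,x)\}$. Split
$$\Gamma(s)u(x)=\iint t^{s-1}H_t(x,z)f(z)\,dz\,dt$$
into four parts.

* The part $t\ge r^2$ is at most $Cw(x,r)$.
* If $t\le r^2$ and $d(x,z)\ge r$, the Gaussian bounds give $H_t\le CH_{2r^2}$. This part is at most $Cr^{2s}F(x,2r^2)\le Cw(x,r)$.
* The part with $t\le r^2$ and $h(x)/2\le d(x,z)<r$ is at most $C_Kh(x)^{-2\delta}$, by (20) and (21).
* The remaining part is at most $\kappa\omega_J\sup_{B(x,h(x)/2)}u$.

So the finite number $N=\sup_{\mathcal A}h^{2\delta}u$ satisfies $N\le C\omega_JN+C_K$. Fix $J$ with $C\omega_J\le\frac12$. Then $u\le C_Kr^{-2\delta}$ on the middle third of $\mathcal A$. The lemma follows from (16), since $v$ is increasing in $y$. ∎

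### 5.3. A sup–inf estimate

Put $P^*(x)=\sup_{y>0}P(x,y)$ if $s<2$, and $P^*(x)=P(x,0)$ if $s=2$. By Lemma 4 and (15), $P^*$ is positive and locally bounded.

**Lemma 8.** *There are $K$ and $\varepsilon\in(0,\frac12)$ with the following property. If $P^*\le\Lambda$ on $B_{4R}$ and $P^*(x_0)>(1-\varepsilon)\Lambda$, then $v(x_0,R)\ge\Lambda R^2/K$.*

*Proof.* Rescale so that $\Lambda=1$. We will choose $K>4$ first and $\varepsilon$ afterwards.

Suppose the conclusion fails. Since $v/y^2\to\infty$ as $y\to0$, there is $r<R$ with $v(x_0,r)=r^2/K$. By (15),
$$v\le er^2/K\le r^2\quad\text{on }B_r\times[0,r].\tag{22}$$
Choose $(x_0,y_0)\in Y$ with $P(x_0,y_0)>1-\varepsilon$. By (15), $v(x_0,y_0)\ge y_0^2/4$. The monotonicity of $v/y^2$ then gives $y_0<r$.

We have $v(\cdot,0)\ge\frac12$ on $B_{2r}$ by (15), so Lemma 7 applies. Let $\Omega=Y\cap(B_\rho\times[0,r))$. On its relative boundary $\partial\Omega$ in $Y$ we have $v\ge r^2/C_K$.

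Testing (17) with $1_\Omega(P-\sup_{\partial\Omega}P)_+$ gives $\sup_{\partial\Omega}P>1-\varepsilon$. By (16),
$$\inf_{Q_{2r}}\Theta\le C_K\varepsilon r^{-2\delta-2}.$$

Let $E=B_r\times(r/2,r)$ if $s<2$, and $E=B_{r/2}\times\{0\}$ if $s=2$. By (22), $\varphi\ge cr^{-2\delta-2}$ on $E$. Take $\varepsilon$ small in terms of $K$. Then (19) and Chebyshev's inequality show that $P\ge\frac12$ on at least half of $E$, measured by unweighted volume.

If $s<2$, integrating $v_y=yP$ over $E$ shows that the mean of $v(\cdot,r)$ over $B_r$ is at least $r^2/16$. This contradicts (22) once $K>16e$.

If $s=2$, then (18) and $W\le2vP$ give $\Delta v\ge2P$ at $y=0$. Hence
$$\tfrac12|B_{r/2}|\le\int\zeta_r\Delta v=\int v\,\Delta\zeta_r\le C(n)|B_r|/K .$$
This is impossible for large $K=K(n)$. ∎

We claim that
$$P^*(x_1)\le C\,\frac{v(x_1,R_1)}{R_1^2}\qquad\text{for all }x_1\in M,\ R_1>0.\tag{23}$$
Let $h=R_1-d(x_1,\cdot)$ and $N=\sup_{B(x_1,R_1)}h^2P^*$. Choose $x_0$ in this ball with $h^2P^*(x_0)>(1-\varepsilon/2)N$. Lemma 8 applies with
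$$R=\frac{\varepsilon h(x_0)}{16},\qquad\Lambda=\frac N{(1-\varepsilon/4)^2h(x_0)^2}.$$
Together with (15), it gives
$$cR_1^2P^*(x_1)\le cN\le v(x_0,R)\le v(x_0,R_1)\le e\,v(x_1,R_1),$$
which proves (23).

### 5.4. Conclusion

Fix $o\in M$. For $R\ge1$, (23) and (15) give $P^*(x)\le Ce^{d(o,x)/R}v(o,1)$. Letting $R\to\infty$ shows that $P^*$ is bounded. Rescale so that $P^*\le1$. Then $v(\cdot,0)\ge\frac12$ on $M$.

By (23) at $o$, there is a fixed $K$ with $v(o,r)\ge r^2/K$ for all $r$. So Lemma 7 applies at $o$ for every $r$. It provides a Lipschitz cutoff $\eta$ on $Y$, equal to $1$ on $Q_r$ and vanishing outside $Q_{2r}$, such that $|D\eta|\le C/r$ and $v\ge cr^2$ wherever $D\eta\ne0$.

Test (17) with $\eta^2P$ and use (16) and $n\le m$:
$$\int_{Q_r}\varphi^2|DP|^2d\mathfrak m\le4\int\varphi^2P^2|D\eta|^2d\mathfrak m\le Cr^{-4\delta-6}\,r^{n+4-2s}\le Cr^{-2\delta-2}.$$
Letting $r\to\infty$ shows that $P$ is a positive constant on $Y$. By the strictness in Lemma 6, $W=0$ on $Y$.

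On a slice $M\times\{y\}$ of $Y$, equation (4), or (18) if $s=2$, and the definition of $W$ now give
$$\Delta v=mP,\qquad|\nabla v|^2=2Pv-1-y^2P^2 .$$
By Bochner's formula,
$$mP^2=|\nabla^2v|^2+\mathrm{Ric}(\nabla v,\nabla v)\ge\frac{m^2}nP^2 .$$
Since $m\ge n$, it follows that $m=n$ and $\nabla^2v=Pg$. So $n>2s$ and $p$ is critical.

A complete manifold carrying a function whose Hessian is a positive constant multiple of the metric is Euclidean (Tashiro [17]). Thus $M=\mathbb R^n$, and
$$v(x,0)=v(x,y)-\tfrac12Py^2=\frac{1+P^2|x-x_0|^2}{2P}$$
for some $x_0$. Since $u=\psi(0)v(\cdot,0)^{-\delta}$, the Theorem is proved. ∎

## 6. Proof of the Corollary

In both cases we show that $u=I_s(u^p)$.

**Case 1.** For $0<s<1$, set
$$(-\Delta)^s\phi=\frac s{\Gamma(1-s)}\int_0^\infty(\phi-e^{r\Delta}\phi)\,r^{-1-s}dr .$$
A distributional solution satisfies $\int u\,(-\Delta)^s\phi=\int u^p\phi$ for all $\phi\in C_c^\infty(M)$. The definition includes the usual tail condition that makes the left side meaningful: $\int_1^\infty t^{-1-s}e^{t\Delta}u(x)\,dt<\infty$ for one, and hence every, $x$.

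Fix $x$, and write $\mu(t)=e^{t\Delta}u(x)$ and $F(t)=e^{t\Delta}(u^p)(x)$. For fixed $t>0$ let $\phi_R=(1-\zeta_R)H_t(x,\cdot)$. The Gaussian bounds give $|\phi_R|+|\Delta\phi_R|\le o(1)H_{2t}(x,\cdot)$ as $R\to\infty$. Hence
$$\int u\,|\phi_R-e^{r\Delta}\phi_R|\le o(1)\min\Big\{\int_0^r\mu(2t+r')\,dr',\ \mu(2t)+\mu(2t+r)\Big\}.$$
So we may test the equation with $\zeta_RH_t(x,\cdot)$ and let $R\to\infty$. This gives
$$F(t)=\frac s{\Gamma(1-s)}\int_0^\infty\frac{\mu(t)-\mu(t+r)}{r^{1+s}}\,dr=-\frac1{\Gamma(1-s)}\int_0^\infty\frac{\mu'(t+r)}{r^s}\,dr .$$
The last integral converges absolutely, by the tail condition and $\mu'(t)\ge-\frac n{2t}\mu(t)$. Fubini's theorem, the beta integral and integration by parts yield, for $T>0$,
$$\frac1{\Gamma(s)}\int_0^Tr^{s-1}F(t+r)\,dr=\mu(t)-\frac{\sin\pi s}\pi\int_T^\infty\frac{T^s\,\mu(t+r)}{r(r-T)^s}\,dr .$$

In particular, $\int_1^\infty r^{s-1}F(r)\,dr<\infty$. Since $F\ge\mu^p$ and $t^{n/2}\mu$ is nondecreasing, $\mu(t)\to0$ as $t\to\infty$. The last term above is an average of $\mu$ over $(t+T,\infty)$, so it tends to $0$ as $T\to\infty$. Letting $T\to\infty$ and then $t\to0$ gives $u=I_s(u^p)$.

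**Case 2.** Positive harmonic functions on $M$ are constant, by Yau's theorem. The Riesz decomposition of the nonnegative superharmonic functions $-\Delta u$ and $u$ therefore reads
$$-\Delta u=I_1(u^p)+c_1,\qquad u=I_1(-\Delta u)+c_2,\qquad c_1,c_2\ge0 .$$
Since $I_11=\infty$, both constants vanish. Thus $u=I_1I_1(u^p)=I_2(u^p)$. ∎

## References

1. A. Björn, J. Björn, *Nonlinear Potential Theory on Metric Spaces*, EMS, 2011.
2. D. Bakry, Z. Qian, Some new results on eigenvectors via dimension, diameter, and Ricci curvature, *Adv. Math.* 155 (2000).
3. L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian, *Comm. PDE* 32 (2007).
4. S.-Y. A. Chang, M. d. M. González, Fractional Laplacian in conformal geometry, *Adv. Math.* 226 (2011).
5. J. Cheeger, T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, *Ann. of Math.* 144 (1996).
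6. W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, *Comm. Pure Appl. Math.* 59 (2006).
7. G. Ciraolo, A. Farina, C. C. Polvara, Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a P-function approach, 2024.
8. J. Dou, B. Shi, T. Wu, H. Zhu, Classification of positive solutions to a class of Laplace equations with a gradient term, arXiv:2511.20205.
9. B. Gidas, J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, *Comm. Pure Appl. Math.* 34 (1981).
10. J. He, L. Sun, Y. Wang, Rigidity for the critical $p$-Laplace equation on Riemannian manifolds, arXiv:2612.13249.
11. H. Li, T. Wu, X. Zhou, Classification of solutions to a critical fourth-order equation on complete non-compact manifolds, arXiv:2609.07657.
12. Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, *J. Eur. Math. Soc.* 6 (2004).
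13. P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).
14. X.-N. Ma, T. Wu, W. Wu, preprint on the subcritical biharmonic equation on complete manifolds, 2025; result as quoted in [11].
15. L. Saloff-Coste, *Aspects of Sobolev-Type Inequalities*, Cambridge University Press, 2002.
16. P. R. Stinga, J. L. Torrea, Extension problem and Harnack's inequality for some fractional operators, *Comm. PDE* 35 (2010).
17. Y. Tashiro, Complete Riemannian manifolds and some vector fields, *Trans. Amer. Math. Soc.* 117 (1965).
18. Y. R.-Y. Zhang, Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality, arXiv:2608.09113.
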